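# Stability and convergence of RBF-FD methods on scattered nodes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The radial basis function finite difference (RBF-FD) method discretizes a PDE by differentiating a local interpolant at each of $n$ scattered nodes. Its consistency is well understood, but the stability of the resulting square system has been an open problem. We prove stability in the maximum norm for the standard scheme, built from a polyharmonic kernel and polynomials of any degree $k\ge2$, for second order elliptic operators on tori and closed manifolds. The result holds for all sufficiently dense quasi-uniform node sets, once the stencil size exceeds a constant independent of $n$. The method converges with order $k-1$, attains the optimal recovery rate on Hölder classes, and has no spurious eigenvalues in bounded sets.

We then consider the Poisson equation on bounded Lipschitz domains. There we prove stability and the same order of convergence after adding a correction in a fixed number of node layers at the boundary. The main tool is an inequality which bounds the continuous residual by the discrete one without oversampling.

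## 1. Introduction

We study meshless finite difference methods for elliptic equations. Our aim is an a priori convergence theory for a widely used method of this kind, RBF-FD, on nodes with no lattice structure.

Consider the equation
$$Lu=f\quad\text{on }M,\tag{1.1}$$
a set $X\subset M$ of $n$ nodes, and for each $\xi\in X$ a *stencil* $S_\xi\subset X$. We fix $\rho\ge1$ and assume the following.

**A1:** $M$ is a smooth, compact, connected Riemannian manifold without boundary, of dimension $d\ge2$.

**A2:** $L$ is a second order operator with smooth real coefficients, whose leading coefficients form a positive definite matrix.

**A3:** Distinct nodes are at distance at least $h$, and every point of $M$ is within $\rho h$ of a node.

**A4:** $X\cap B(\xi,Kh)\subset S_\xi\subset B(\xi,\rho Kh)$ for all $\xi\in X$.

Thus $n\asymp h^{-d}$, and each stencil has $\asymp K^d$ nodes. Stencils made of a fixed number of nearest neighbors satisfy **A4** after enlarging $\rho$. Boundaries are postponed to §6.

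### 1.1 The RBF-FD method

Fix $\beta>2$. Let $\phi(x)=|x|^\beta\log|x|$ if $\beta$ is an even integer, and $\phi(x)=|x|^\beta$ otherwise. Fix an integer $k\ge\max\{2,\lfloor\beta/2\rfloor\}$, and let $\Pi_k$ be the polynomials of degree at most $k$. If the finite set $S\subset\mathbb R^d$ is unisolvent for $\Pi_k$, then any data $y$ on $S$ have a unique interpolant
$$I_Sy=\sum_{\eta\in S}\mu_\eta\phi(\cdot-\eta)+q,\qquad q\in\Pi_k,\quad \mu\perp\Pi_k,$$
see [25, Chapter 8]. Here $\mu\perp\Pi_k$ means that $\langle\mu,p\rangle:=\sum_\eta\mu_\eta p(\eta)=0$ for all $p\in\Pi_k$. This interpolation commutes with dilations and rigid motions.

For each $x\in M$ fix a chart $\kappa_x:B(x,r_0)\to\mathbb R^d$ with $\kappa_x(x)=0$, whose differential at $x$ is an isometry. We assume that the derivatives of these charts and of their inverses are bounded uniformly in $x$. We take $r_0\le1$ so small that they distort distances by a factor at most $2$. The RBF-FD operator acts on $v\in\mathbb C^X$ by
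$$L_hv(\xi):=L\big[\big(I_{\kappa_\xi(S_\xi)}(v\circ\kappa_\xi^{-1})\big)\circ\kappa_\xi\big](\xi),\qquad\xi\in X,$$
and the method solves the square sparse system $L_hu_h=f|_X$.

On a flat torus, with translations as charts, this is the usual scheme [4, 12, 23]. On an embedded surface, with orthogonal projections as charts, it is the tangent plane method, see [26]. The common kernels $|x|^3,|x|^5,|x|^7$ are included.

Throughout, $\|\cdot\|$ is the maximum norm or the associated operator norm, and $C^\sigma$ is the usual Hölder space. Constants in $\lesssim$ may depend on $M$, the charts, $L,\beta,k,\rho$ and fixed exponents or angles. They never depend on $X$ or $h$, and they depend on $K$ only where we say so.

### 1.2 Overview of this paper

The truncation error of kernel-based difference formulas is well understood [9]. Convergence also requires a uniform bound on $L_h^{-1}$. Experiments indicate such a bound when the stencils are large enough [4], and it can be checked a posteriori for a given matrix [19].

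The a priori results that we know concern other schemes. Formulas with nonnegative off-center weights obey a maximum principle [10, 20], but they cannot be exact on $|x-\xi|^4$, so their consistency order is at most two. Least squares variants, with more equations than unknowns, are analyzed in [24] and, on closed manifolds, in [8]. On the sphere, [11, 15] study global kernel differentiation matrices and sparse versions whose stencil sizes grow like a power of $\log n$. We are not aware of a convergence proof for the square RBF-FD system with bounded stencils on general quasi-uniform nodes, even on a torus.

We address four questions.

**Q1:** Does a stencil size independent of $n$ make RBF-FD stable on all quasi-uniform nodes?

**Q2:** Can $L_h$ have spurious or unstable eigenvalues?

**Q3:** Does the method make optimal use of the $n$ values of $f$?

**Q4:** Are there stable square schemes of every order, with bounded stencils, on scattered nodes in a domain with boundary?

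Theorems 5.1–5.3 answer **Q1–Q3** under **A1–A4**, and Theorem 6.2 answers **Q4**.

Our starting point is the analysis of consistent PINNs by Bonito, DeVore, Petrova and Siegel [6, §§6–7]. They bound the continuous norm of the residual by a discrete norm of its point values plus a remainder, and then let the stability of the PDE control the error. Their remainder involves a stronger smoothness norm of the approximant, which has to be controlled separately. We prove an inequality of the same form for RBF-FD. It differs in two ways:

- there is only one residual value per unknown;
- the remainder is a small multiple of a norm which the PDE itself controls, so it can be absorbed.

In §2 we prove a Liouville theorem for splines on infinite point sets. In §3 we show that large stencils behave like these splines. We combine the two facts in §4 to discretize the residual. That step uses rescaling, as in Simon's proof of the Schauder estimates [21], and limits of point sets, as in Beurling's sampling theory [5]. The main theorems are in §5 and §6. Auxiliary results are proved in the Appendix.

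## 2. Splines on infinite point sets

Put $m:=(\beta+d)/2$, so that $m>2$ and $2m-2>d$. We multiply $\phi$ by a constant so that its Fourier transform is $|\omega|^{-2m}$ away from the origin. For the rest of the paper fix
$$2<t<\min\{3,m\}.$$
Note that $t<2m-2$. We write $\langle x\rangle:=1+|x|$, and say that a function has *growth* $\tau$ if it is $O(\langle x\rangle^\tau)$.

Let $\mathcal Y$ be the family of sets $Y\subset\mathbb R^d$ with separation at least $1/2$ such that every point of $\mathbb R^d$ is within $2\rho+1$ of $Y$. We write $Y_j\to Y$ if, in every ball whose boundary misses $Y$, the points of $Y_j$ converge one-to-one to those of $Y$. Every sequence in $\mathcal Y$ has a convergent subsequence.

We shall use a standard fact about polynomials. Let $Z$ be a $1/2$-separated subset of a ball $B$ of radius $R$, and suppose that $Z$ is $(2\rho+1)$-dense in a ball $B'\subset B$ of radius $cR$. If $R$ is large enough, then
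$$\sup_B\,(|q|+R|\nabla q|)\le C(c)\Big(\frac1{\#Z}\sum_{\eta\in Z}|q(\eta)|^2\Big)^{1/2},\qquad q\in\Pi_k.\tag{2.1}$$
Indeed, by Markov's inequality, $|q|\ge\frac12\sup_{B'}|q|$ at $\gtrsim R^d$ points of $Z$.

### 2.1 Interpolation

Call $P\in C^\infty(\mathbb R^d\setminus\{0\})$ *admissible of order* $\gamma>d$ if
$$|\partial^\nu P(\omega)|\le C_\nu|\omega|^{\gamma-|\nu|}\ \text{ for all }\nu,\qquad \operatorname{Re}P\ge c|P|>0,\qquad |P(\omega)|\ge c|\omega|^\gamma\ \text{ for }|\omega|\ge1.$$
Define $\Phi_P$ by $\widehat\Phi_P=1/(1+P)$. Near the origin, $\widehat\Phi_P-1$ obeys the same derivative bounds as $P$. A dyadic decomposition in frequency therefore shows that $\Phi_P$ is continuous and $|\Phi_P(x)|\le C\langle x\rangle^{-d-\gamma}$.

Let $0<\tau<\gamma$. A continuous function $s$ of growth $\tau$ is a *$P$-spline on $Y$* if
$$s=\Phi_P*s+\Phi_P*\mu,\qquad \Phi_P*\mu:=\sum_{\eta\in Y}\mu_\eta\Phi_P(\cdot-\eta),\tag{2.2}$$
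for some $\mu$ of growth $\tau$. This is an absolutely convergent form of the equation $P(D)s=\sum_\eta\mu_\eta\delta_\eta$.

For a kernel $E$ put
$$[E]_\tau:=\sup_x\int|E(x,x')|\langle x-x'\rangle^\tau\,dx',$$
with a sum in place of the integral if $x'$ ranges over $Y$. This norm is submultiplicative, and it bounds the action of $E$ on functions of growth $\tau$.

**Theorem 2.1.** *Let $P$ be admissible of order $\gamma$, let $0<\tau<\gamma$, and let $Y\in\mathcal Y$. For any data $y$ on $Y$ of growth $\tau$, there is exactly one $P$-spline $s$ of growth $\tau$ with $s|_Y=y$. The maps $y\mapsto s$ and $y\mapsto\mu$ are given by kernels independent of $\tau$, whose norms $[\cdot]_\tau$ are bounded uniformly in $Y$.*

Results of this type are known for lattices [7], and for scattered points and kernels of integer order [14, 17]. The version we need is proved in §8.1.

When $P=|\omega|^{2m}$, we write $\Phi:=\Phi_P$ and $I_Yy:=s$. In this case $\Phi\in C^2$ and $|\partial^\nu\Phi(x)|\lesssim\langle x\rangle^{-d-2m}$ for $|\nu|\le2$. Hence (2.2) can be differentiated twice, and these derivatives of $s$ also have growth $\tau$. The next lemma is proved in §8.2.

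**Lemma 2.2.** *Let $0<\tau<2m$, $|\nu|\le2$ and $Y\in\mathcal Y$.*

(i) *There are real weights $w^Y$ with $\partial^\nu I_Yy(0)=\langle w^Y,y\rangle$ and $\sum_\eta|w^Y_\eta|\langle\eta\rangle^\tau\lesssim1$.*

(ii) *$I_Y$ reproduces the polynomials of degree less than $2m$ and the functions $\phi(\cdot-\eta)$, $\eta\in Y$.*

(iii) *Let $Y_j\to Y$ in $\mathcal Y$, and let data $y_j$ on $Y_j$, bounded by $C\langle\cdot\rangle^\tau$, converge pointwise to $y$. Then $\partial^\nu I_{Y_j}y_j\to\partial^\nu I_Yy$ pointwise.*

### 2.2 A Liouville theorem

Let $L_0=\sum a_{ij}\partial_i\partial_j$, where $(a_{ij})$ is a constant, real, positive definite matrix. The residual of a spline is a spline for another symbol, with the same knots. It is therefore determined by its values at the knots, and this is why no oversampling will be needed. A related definiteness property underlies the analysis of global matrices in [11, 15].

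**Theorem 2.3.** *Let $\lambda\in\mathbb C\setminus(-\infty,0)$, $Y\in\mathcal Y$ and $s=I_Yy$, where $y$ has growth $t$. If $(\lambda-L_0)s=0$ on $Y$, then $(\lambda-L_0)s=0$ on $\mathbb R^d$. Consequently $s\in\Pi_2$ if $\lambda=0$, and $s=0$ otherwise.*

*Proof.* Let $b(\omega):=\lambda+\sum a_{ij}\omega_i\omega_j$ and $\vartheta:=\frac12\arg\lambda$, with $\vartheta=0$ if $\lambda=0$. The argument of $b$ lies between $0$ and $2\vartheta$. Hence
$$P:=e^{i\vartheta}|\omega|^{2m}/b$$
satisfies $\operatorname{Re}P\ge|P|\cos\vartheta$, and it is admissible of order $2m-2$.

We claim that $g:=(\lambda-L_0)s$ is a $P$-spline. Given a Schwartz function $\psi$, define $\zeta$ by $\widehat\zeta=e^{i\vartheta}(1+|\omega|^{2m})\widehat\Phi_P\widehat\psi$. As for $\Phi_P$, we have $\zeta(x)=O(\langle x\rangle^{-d-(2m-2)})$. Also
$$\widehat\zeta\,\widehat\Phi=e^{i\vartheta}\widehat\Phi_P\widehat\psi,\qquad \widehat\zeta\,(1-\widehat\Phi)=(1-\widehat\Phi_P)\,b\,\widehat\psi.$$
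Convolve the identity $s-\Phi*s=\Phi*\mu$ with $\zeta$. Since $t<2m-2$, Fubini's theorem applies and gives
$$\psi*(g-\Phi_P*g)=e^{i\vartheta}\psi*\Phi_P*\mu.$$
As $\psi$ is arbitrary, the claim follows.

Since $g|_Y=0$, the uniqueness in Theorem 2.1 gives $g=0$. Thus $b\widehat s=0$. If $\lambda\ne0$, then $b$ has no zeros and $s=0$. If $\lambda=0$, then $s$ is a polynomial, of degree at most $2$ because $t<3$. ∎

## 3. Stencil weights

As a stencil grows, the appended polynomials have less and less effect on its weights; see [3] for a study of this phenomenon. We need a quantitative version that is uniform in the nodes and controls a moment of order greater than two.

**Theorem 3.1.** *There are $K_1,\epsilon_0>0$ with the following property. Let $K\ge K_1$, $Y\in\mathcal Y$ and $Y\cap B(0,K/2)\subset S\subset Y\cap B(0,2\rho K)$. Then $S$ is unisolvent for $\Pi_k$, and all data with $|y_\eta|\le\langle\eta\rangle^t$ satisfy*
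$$|\partial^\nu(I_Sy-I_Yy)(0)|\lesssim K^{-\epsilon_0},\qquad|\nu|\le2.$$

*Proof.* Unisolvence follows from (2.1). Write $\partial^\nu I_Sy(0)=\langle w^S,y\rangle$. Since $t<m$, we can fix a noninteger $\tau$ with $\max\{\beta,m+t\}<\tau<2m$.

We first build a formula on $S$ that is exact on $\Pi_k$ and close to $w^Y$. Let $w'$ be the restriction of $w^Y$ to $B(0,K/2)$, and put $\Lambda(q):=\partial^\nu q(0)-\langle w',q\rangle$. Let $q$ be a monomial in $x/K$ of degree $j\le k$. If $j<\tau$, then $w^Y$ is exact on $q$, so
$$|\Lambda(q)|\le\sum_{|\eta|\ge K/2}|w^Y_\eta|\,(|\eta|/K)^j\lesssim K^{-\tau}.$$
If $j>\tau$, then $\partial^\nu q(0)=0$, so
$$|\Lambda(q)|\le\sum_{|\eta|<K/2}|w^Y_\eta|\,(|\eta|/K)^\tau\lesssim K^{-\tau}.$$
By (2.1) and the Hahn–Banach theorem, $\Lambda$ is represented on $\Pi_k$ by real weights $w''$ on $Y\cap B(0,K/2)$ with $\|w''\|_{\ell_1}\lesssim K^{-\tau}$. Set
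$$\mu:=w^S-w'-w'',\qquad e:=w^Y-w'-w''.$$
Then $\mu$ is supported in $S$, $\mu\perp\Pi_k$, $e\perp\Pi_{\lfloor\beta/2\rfloor}$, and
$$\sum_\eta|e_\eta|\langle\eta\rangle^a\lesssim K^{a-\tau},\qquad0\le a\le\tau.\tag{3.1}$$

Next we estimate $\mu$. Let $\mathcal E(c,c'):=\sum_{\eta,\eta'}c_\eta c'_{\eta'}\phi(\eta-\eta')$. For real, finitely supported $c\perp\Pi_{\lfloor\beta/2\rfloor}$ we have
$$\mathcal E(c,c)=(2\pi)^{-d}\int\Big|\sum_\eta c_\eta e^{-i\eta\cdot\omega}\Big|^2|\omega|^{-2m}d\omega\gtrsim\|c\|_{\ell_2}^2,\tag{3.2}$$
by [25, Chapter 8] and (8.1) below. The inequality $\mathcal E(c,c)\ge0$ persists for infinitely supported $c\perp\Pi_{\lfloor\beta/2\rfloor}$ with a finite absolute moment of order $\tau$. To see this, truncate $c$, restore the vanishing moments on a fixed finite set, and pass to the limit.

Both $I_S$ and $I_Y$ reproduce $\phi*\mu$. Hence $\langle w^S-w^Y,\phi*\mu\rangle=0$, which says that $\mathcal E(\mu,\mu)=\mathcal E(e,\mu)$. Therefore
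$$0\le\mathcal E(e-\mu,e-\mu)=\mathcal E(e,e)-\mathcal E(\mu,\mu).$$
For $\beta<\beta'<\tau$ we have $|\phi(x-x')|\lesssim\langle x\rangle^{\beta'}+\langle x'\rangle^{\beta'}$. So (3.1) and (3.2) give $\|\mu\|_{\ell_2}^2\lesssim K^{\beta'-2\tau}$. Since $\#S\lesssim K^d$,
$$\sum_\eta|w^S_\eta-w^Y_\eta|\langle\eta\rangle^t\le\sum_\eta(|\mu_\eta|+|e_\eta|)\langle\eta\rangle^t\lesssim K^{t+(d+\beta')/2-\tau}.$$
The exponent is negative when $\beta'$ is close to $\beta$. ∎

From now on $K\ge K_1$ and $2\rho Kh\le r_0$. To apply the theorem at $\xi\in X$, take $S=h^{-1}\kappa_\xi(S_\xi)$. Add to $S$ a maximal collection of points outside $B(0,K/2)$ that keeps the separation at least $1/2$. This gives a set $Y_\xi\in\mathcal Y$, and we extend data from $S$ to $Y_\xi$ by zero. By Theorem 3.1 and Lemma 2.2(i), $L_h$ is well defined and
$$|L_hv(\xi)|\lesssim h^{-2}\max_{\eta\in S_\xi}\,(1+\operatorname{dist}(\xi,\eta)/h)^{-t}|v(\eta)|.$$
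Applying this to a Taylor remainder in the chart $\kappa_\xi$ gives the consistency estimate
$$|L_h\psi(\xi)-L\psi(\xi)|\lesssim K^{(\sigma+2-t)_+}h^\sigma\|\psi\|_{C^{\sigma+2}},\qquad0<\sigma\le k-1.\tag{3.3}$$
For $\sigma=t-2$ it is uniform in $K$.

## 4. Discretizing the residual

To compare $L_h$ with $L$, we extend nodal values to smooth functions. The extension is used only in the analysis. For small $h$ there is a linear map $J:\mathbb C^X\to C^\infty(M)$ with $(Jv)|_X=v$ such that, for $j=0,1,2$ and $2\le a\le k+1$,
$$|\nabla^jJv(x)|\lesssim h^{-j}\max_{X\cap B(x,C_1h)}|v|,\qquad|\nabla^j(J\psi-\psi)(x)|\lesssim h^{a-j}\|\psi\|_{C^a(B(x,C_1h))}.\tag{4.1}$$
To construct it, let $p_\xi$ be the least squares polynomial of degree $k$, in the chart $\kappa_\xi$, for the values of $v$ within a large fixed multiple of $h$ from $\xi$. Glue the $p_\xi$ with a smooth partition of unity at scale $h$. Then correct the nodal values with bumps supported in the balls $B(\xi,h/2)$. The bounds follow from (2.1) and Taylor's formula.

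We also need the following form of interior regularity, proved in §8.3.

**Lemma 4.1.** *Let $4h\le r\le r_0$, and let $U\in C^2(B(x,r))$ satisfy $|LU|\le1$ and $|U|\le r^2$. Then $|\nabla U|\lesssim r$ on $B(x,r/8)$. Moreover, there is a quadratic polynomial $q$ in the chart $\kappa_x$, with coefficients $O(\log(1/h))$, such that*
$$|U-q|\lesssim h^2(1+\operatorname{dist}(\cdot,x)/h)^t\quad\text{on }B(x,r/8).$$

Fix $\theta\in(\pi/2,\pi)$ and let $\Sigma:=\{\lambda:|\arg\lambda|\le\theta\}\cup\{0\}$. The next theorem is our counterpart of the norm comparisons in [6, §6].

**Theorem 4.2.** *For every $\varepsilon>0$ there is $N$ with the following property. Let $K\ge N$, $NKh\le r\le r_0$, $\lambda\in\Sigma$ and $x\in M$. Then for every $v\in\mathbb C^X$, the function $U=Jv$ satisfies*
$$|(\lambda-L)U(x)|\le N\max_{X\cap B(x,Nh)}|(\lambda-L_h)v|+\varepsilon\sup_{B(x,r)}\big(|LU|+(|\lambda|+r^{-2})|U|\big).\tag{4.2}$$

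*Proof.* Suppose that there is a counterexample for each large integer $N$. We suppress the index $N$ and pass to subsequences freely. The supremum in (4.2) dominates the left side, so it is positive, and we normalize it to be $1$. Then
$$|(\lambda-L)U(x)|>\varepsilon,\qquad|(\lambda-L_h)v|\le1/N\ \text{ on }X\cap B(x,Nh).\tag{4.3}$$
Also $K\to\infty$, $Kh\to0$ and $r/(Kh)\to\infty$.

In the coordinates $h^{-1}\kappa_x$, the nodes converge to a set $Y\in\mathcal Y$. For $z\in Y$, let $\xi_z$ denote the node converging to $z$. The principal part of $L$ at $x$, written in the chart $\kappa_x$, converges to an operator $L_0$ as in §2.2. Finally, $h^2\lambda\to\lambda_0\in\Sigma\cup\{\infty\}$.

We first identify the limit of the scheme. Let $g$ be nodal functions with $|g|\lesssim h^2(1+\operatorname{dist}(\cdot,x)/h)^t$ in $B(x,r/8)$, and suppose that $h^{-2}g(\xi_z)\to y_z$ for all $z\in Y$. Then
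$$L_hg(\xi_z)\to L_0I_Yy(z),\qquad z\in Y.\tag{4.4}$$
Indeed, the stencil of $\xi=\xi_z$ eventually lies in $B(x,r/8)$. With $S=h^{-1}\kappa_\xi(S_\xi)$, dilation invariance gives
$$L_hg(\xi)=\sum_{|\nu|\le2}c_\nu h^{2-|\nu|}\,\partial^\nu I_S(h^{-2}g)(0),$$
where the $c_\nu$ are the coefficients of $L$ at $\xi$ in the chart $\kappa_\xi$. By Theorem 3.1, replacing $I_S$ by $I_{Y_\xi}$ changes this by $o(1)$. Along subsequences, the transition maps from $h^{-1}\kappa_x$ to $h^{-1}\kappa_\xi$ converge locally in $C^1$ to a rigid motion, and $Y_\xi$ converges to the image of $Y$. Spline interpolation commutes with rigid motions, so Lemma 2.2(iii) gives (4.4).

We now contradict (4.3) in each of three cases.

**Case 1:** $\lambda_0=\infty$. Since $|v|\le1/|\lambda|$ in $B(x,r)$, we have $h^{-2}v\to0$ uniformly there. By (4.4), $L_hv(\xi_z)\to0$, and then (4.3) gives $\lambda v(\xi_z)\to0$. By (4.1), both $\lambda U(x)$ and $LU(x)$ tend to zero.

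**Case 2:** $0<|\lambda_0|<\infty$. Now $h^{-2}v$ is bounded in $B(x,r)$, so it converges to bounded data $y$ on $Y$. By (4.3) and (4.4), $(\lambda_0-L_0)I_Yy=0$ on $Y$. Theorem 2.3 gives $y=0$. Again $\lambda U(x)$ and $LU(x)$ tend to zero.

**Case 3:** $\lambda_0=0$. Put $R:=\min\{r,|\lambda|^{-1/2}\}$, so that $R/h\to\infty$ and $|U|\le R^2$ on $B(x,R)$. Lemma 4.1 gives $|\nabla U|\lesssim R$ on $B(x,R/8)$. Since $|\lambda|Rh\le|\lambda|^{1/2}h\to0$,
$$\lambda v(\xi_z)-\lambda U(x)\to0,\qquad z\in Y.\tag{4.5}$$
Let $q$ be the polynomial of Lemma 4.1 for the radius $r$, and let $g:=v-q$ at the nodes. We may assume that $h^{-2}g(\xi_z)\to y_z$, where $y$ has growth $t$. Since $\|q\|_{C^3}\lesssim\log(1/h)$, estimate (3.3) with $\sigma=t-2$ and (4.1) give
$$L_hq(\xi_z)=Lq(x)+o(1),\qquad LJq(x)=Lq(x)+o(1).\tag{4.6}$$
In particular,
$$(\lambda-L)U(x)=\big(\lambda U(x)-Lq(x)\big)-LJg(x)+o(1).\tag{4.7}$$
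The left side and $LJg(x)$ are bounded. So we may assume that $\lambda U(x)-Lq(x)\to c\in\mathbb C$.

By (4.3)–(4.6), the spline $s=I_Yy$ satisfies $L_0s=c$ on $Y$. Subtract from $s$ a quadratic $q_0$ with $L_0q_0=c$ and apply Theorem 2.3. We find that $s\in\Pi_2$ and $L_0s\equiv c$.

The functions $\psi:=h^2s(h^{-1}\kappa_x)$ are bounded in $C^3$, and $g-\psi=o(h^2)$ at the nodes of $B(x,C_1h)$. By (4.1),
$$LJg(x)=L\psi(x)+o(1)\to c.$$
Hence (4.7) tends to zero, which again contradicts (4.3). ∎

## 5. Stability and error control

The stability of the PDE now passes to the scheme.

**Theorem 5.1.** *There are $K_0,c_0,\lambda_*>0$ such that, under **A1–A4** with $K\ge K_0$ and $Kh\le c_0$,*
$$|\lambda|\,\|v\|+\|(\lambda-L)Jv\|\lesssim\|(\lambda-L_h)v\|,\qquad v\in\mathbb C^X,\quad\lambda\in\Sigma,\quad|\lambda|\ge\lambda_*.$$

*Proof.* For large $\lambda_*\ge r_0^{-2}$ we have the classical resolvent estimate
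$$|\lambda|\,\|U\|\lesssim\|(\lambda-L)U\|,\qquad U\in C^2(M),\quad\lambda\in\Sigma,\quad|\lambda|\ge\lambda_*.\tag{5.1}$$
We recall why. If it failed along a sequence with $|\lambda|\to\infty$, we could normalize $\|U\|=1$ and rescale by $|\lambda|^{-1/2}$ at a maximum point of $|U|$. Interior $W^{2,p}$ estimates would give a nonzero bounded solution of $(\lambda_0-L_0)U_0=0$ on $\mathbb R^d$, with $\lambda_0\in\Sigma$ and $|\lambda_0|=1$. The Fourier transform shows that there is no such solution.

Apply Theorem 4.2 with $r=r_0$ at every $x$. By (5.1), the supremum in (4.2) is at most $C\|(\lambda-L)Jv\|$, so
$$\|(\lambda-L)Jv\|\le N\|(\lambda-L_h)v\|+C\varepsilon\|(\lambda-L)Jv\|.$$
Take $\varepsilon=1/(2C)$, $K_0=N$ and $c_0=r_0/N$. The bound on $|\lambda|\|v\|$ then follows from (5.1). ∎

For the rest of this section we fix $K\ge K_0$ and let constants depend on it. Every smallness condition on $h$ is uniform over the nodes and stencils satisfying **A3–A4**.

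**Theorem 5.2.** (i) *Let $E\subset\mathbb C$ be a compact set containing no eigenvalue of $L$. For small $h$, we have $\|(\lambda-L_h)^{-1}\|\le C(E)$ for all $\lambda\in E$.*

(ii) *Fix a disc whose boundary contains no eigenvalue of $L$. For small $h$, it contains equally many eigenvalues of $L$ and of $L_h$, counted with algebraic multiplicity.*

(iii) *Let $L$ be the Laplace–Beltrami operator. For small $h$, zero is a simple eigenvalue of $L_h$, all other eigenvalues satisfy $|\arg\lambda|>\theta$, and $\sup_{T\ge0}\|e^{TL_h}\|\lesssim1$.*

*Proof.* Increase $\lambda_*$ so that $G:=(\lambda_*-L)^{-1}$ exists as a compact operator on $C(M)$. Define
$$G_hf:=J(\lambda_*-L_h)^{-1}(f|_X).$$
By Theorem 5.1 and elliptic regularity, the $G_h$ are uniformly bounded from $C(M)$ to $C^1(M)$. They are therefore collectively compact on $C(M)$. For smooth $f$, Theorem 5.1, (3.3) and (4.1) show that $G_hf\to Gf$ along any sequence of discretizations with $h\to0$. By density, this holds for all $f\in C(M)$.

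We use two results on collectively compact, strongly convergent sequences [1, Chapters 1 and 4]. First, on a compact set of numbers $z$ for which $I-zG$ is invertible, the inverses of $I-zG_h$ eventually exist and are uniformly bounded. Second, a small disc around a nonzero eigenvalue of $G$ eventually contains eigenvalues of $G_h$ of the same total algebraic multiplicity.

Now
$$\big(I-(\lambda_*-\lambda)G_h\big)Jv=J(\lambda_*-L_h)^{-1}(\lambda-L_h)v,$$
so the first result gives (i). The nonzero eigenvalues of $G_h$ are those of $(\lambda_*-L_h)^{-1}$, with the same multiplicities. So the second result, together with (i), gives (ii).

For (iii), take a closed disc centered at $0$ containing no other eigenvalue of $L$. By (ii), it contains exactly one eigenvalue of $L_h$, which is $0$ because $L_h1=0$. Thus $\lambda(\lambda-L_h)^{-1}$ is holomorphic in this disc, and it is uniformly bounded there by (i) and the maximum modulus principle. On the rest of $\Sigma$ it is uniformly bounded by (i) and Theorem 5.1. This locates the spectrum. Since $\theta>\pi/2$, the usual contour integral bounds the semigroup. ∎

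**Theorem 5.3.** *Suppose that $0$ is not an eigenvalue of $L$, and let $u$ solve (1.1). For small $h$, the RBF-FD system has a unique solution $u_h$, and*
$$\|u|_X-u_h\|\le\|u-Ju_h\|\lesssim h^\sigma\|u\|_{C^{\sigma+2}},\qquad0<\sigma\le k-1.$$
*If $\sigma$ is not an integer, the error is $\lesssim n^{-\sigma/d}$ on the class $\|f\|_{C^\sigma}\le1$. No method that uses the values of $f$ at $n$ points has a better order on this class.*

*Proof.* We have $L_h(u|_X-u_h)=L_h(u|_X)-(Lu)|_X$. The error bound follows from Theorem 5.2(i) with $E=\{0\}$, together with (3.3) and (4.1). For noninteger $\sigma$, Schauder theory gives $\|u\|_{C^{\sigma+2}}\lesssim\|f\|_{C^\sigma}$.

The lower bound is the usual bump argument, as in [6]. Given $n$ points, choose $n$ disjoint balls of radius $\asymp n^{-1/d}$ that miss them. A sum of nonnegative bumps on these balls gives $f$ with $\|f\|_{C^\sigma}\le1$ and $\int_Mf\gtrsim n^{-\sigma/d}$. The functions $\pm f$ have the same data, while $\int_Mf=\int_Mu\,L^*1\lesssim\|u\|$. ∎

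## 6. The Dirichlet problem

We now consider $\Delta u=f$ in $\Omega$, with $u=g$ on $\partial\Omega$, under the following assumptions.

**B1:** $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded Lipschitz domain.

**B2:** $X\subset\overline\Omega$ is $h$-separated and $\rho h$-dense in $\overline\Omega$, and $X_b:=X\cap\partial\Omega$ is $\rho h$-dense in $\partial\Omega$.

**B3:** The stencils $S_\xi\subset X$ of the interior nodes satisfy **A4**.

Let $\Delta_h$ be the RBF-FD Laplacian at the interior nodes. Near $\partial\Omega$ its stencils are one-sided. For large $K$ and small $h$, the cone condition shows that the rescaled stencils satisfy (2.1). For fixed $K$ they therefore lie in a compact family of unisolvent configurations, and so
$$|\Delta_hv(\xi)|\le C_Kh^{-2}\max_{S_\xi}|v|.\tag{6.1}$$

We add a penalty term in the spirit of classical boundary interpolation for difference schemes. Let $\delta(x):=\operatorname{dist}(x,\mathbb R^d\setminus\Omega)$. For a parameter $A\ge4$, put
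$$H:=Ah,\qquad V(x):=H^{-2}\big(e^{A-\delta(x)/H}-1\big)_+.$$
Let $\xi^b\in X_b$ be a boundary node nearest to $\xi$. For a second parameter $A'$, let $Q_\xi v\in\Pi_k$ be the least squares fit to $v$ on $X\cap B(\xi,A'h)$. Define
$$D_hv(\xi):=\Delta_hv(\xi)-V(\xi)\big[(v-Q_\xi v)(\xi)-(v-Q_\xi v)(\xi^b)\big],\qquad\xi\in X\cap\Omega.$$
This formula is exact on $\Pi_k$ and uses a bounded number of nodes. It is the standard RBF-FD formula whenever $\delta(\xi)\ge A^2h$.

The role of (5.1) is played by the following lemma, proved in §8.4. Put $\ell:=H+(\delta-AH)_+$.

**Lemma 6.1.** *There are $\alpha\in(0,1)$ and $C_0$, depending only on $\Omega$, with the following property. Let $\Theta:=(V+\ell^{-2})\ell^\alpha$. If $U\in C_c^2(\mathbb R^d)$ and $|(V-\Delta)U|\le\Theta$, then $|U|\le C_0\ell^\alpha$.*

**Theorem 6.2.** *Assume **B1–B3**. Choose $K$, then $A$, then $A'$ sufficiently large, independently of $X$ and $h$. For small $h$,*
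$$\|v\|\le C\|D_hv\|\qquad\text{whenever }v|_{X_b}=0.$$
*Consequently, the square system $D_hu_h=f$ on $X\cap\Omega$, $u_h=g$ on $X_b$, has a unique solution, and*
$$\|u|_X-u_h\|\le Ch^\sigma\|u\|_{C^{\sigma+2}(\overline\Omega)},\qquad0<\sigma\le k-1.$$
*The constants are independent of $X$ and $h$.*

*Proof.* Here constants in $\lesssim$ may depend on $\Omega$, but not on $\varepsilon,K,A,A'$. Place $\Omega$ in a large flat torus, with $r_0=1$. Add nodes outside $\overline\Omega$ so that **A3** holds, and set $v=0$ at these nodes. Stencils at nodes with $\delta>\rho Kh$ still satisfy **A4** on the torus, and only these will enter (4.2). We regard $U=Jv$ as a compactly supported function on $\mathbb R^d$. Define the continuous and discrete residuals
$$\mathcal R:=\sup_{\mathbb R^d}\frac{|(V-\Delta)U|}{\Theta},\qquad\mathcal R^*:=\max_{X\cap\Omega}\frac{|(V-\Delta_h)v|}{\Theta}.$$
By Lemma 6.1,
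$$|U|\lesssim\mathcal R\,\ell^\alpha,\qquad|\Delta U|\lesssim\mathcal R\,\Theta.\tag{6.2}$$

We first show that $\mathcal R\le C\mathcal R^*$. Given $\varepsilon$, let $N$ be as in Theorem 4.2. Take $K\ge N$ large enough for (6.1), and take $A$ large compared with $NK$.

**Case 1:** $\delta(x)\ge2H$. On $B(x,\ell(x)/2)$, the functions $\ell$ and $V+\ell^{-2}$ are comparable to their values at $x$, with absolute constants. Indeed, $\ell$ is $1$-Lipschitz, and if this ball meets the support of $V$, then $\ell(x)\le2H$. For the same reason, the nodes $\xi\in B(x,Nh)$ satisfy
$$|V(x)-V(\xi)|\lesssim(N/A)\,(V(x)+\ell(x)^{-2}).$$
At these nodes, therefore,
$$|(V(x)-\Delta_h)v(\xi)|\lesssim\big(\mathcal R^*+(N/A)\mathcal R\big)\Theta(x).$$
Apply Theorem 4.2 with $\lambda=V(x)$ and $r=\ell(x)/(2+2\operatorname{diam}\Omega)$. Using (6.2), we get
$$|(V-\Delta)U(x)|\lesssim\big(N\mathcal R^*+(N^2/A+\varepsilon)\mathcal R\big)\Theta(x).$$

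**Case 2:** $\delta(x)<2H$. On $B(x,C_1h)$ we have $h^2V\ge E_A:=A^{-2}(e^{A-3}-1)\ge1$. Also $\ell=H$ on the stencils of the interior nodes in this ball. By (6.1) and (6.2), these nodes satisfy
$$|v(\xi)|\le\frac{\mathcal R^*\Theta(\xi)+|\Delta_hv(\xi)|}{V(\xi)}\lesssim\Big(\mathcal R^*+\frac{C_K}{E_A}\mathcal R\Big)H^\alpha.$$
At the other nodes in the ball, $v=0$. Thus (4.1) gives
$$|(V-\Delta)U(x)|\lesssim\big(\mathcal R^*+(C_K/E_A)\mathcal R\big)\Theta(x).$$

Together, the two cases yield
$$\mathcal R\lesssim N\mathcal R^*+(\varepsilon+N^2/A+C_K/E_A)\,\mathcal R.$$
Choose $\varepsilon$ small, then fix $K$, and then take $A$ large. The last term is absorbed, and (6.2) gives
$$\mathcal M:=\max_X\frac{|v|}{\ell^\alpha}\lesssim N\mathcal R^*.\tag{6.3}$$

It remains to compare $V-\Delta_h$ with $D_h$. Since $v(\xi^b)=0$,
$$(V-\Delta_h)v(\xi)=-D_hv(\xi)+V(\xi)\big(Q_\xi v(\xi)-Q_\xi v(\xi^b)\big).$$
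If $V(\xi)\ne0$, then $\ell(\xi)=H$ and $|\xi-\xi^b|\le(A^2+\rho)h$. For large $A'$, (2.1) gives
$$|Q_\xi v(\xi)-Q_\xi v(\xi^b)|\lesssim\frac{A^2+\rho}{A'}\,\mathcal M\,(H+A'h)^\alpha\le C_A(A')^{\alpha-1}\mathcal M H^\alpha.$$
Since $\Theta\ge\ell^{\alpha-2}\gtrsim1$, it follows that
$$\mathcal R^*\lesssim\|D_hv\|+C_A(A')^{\alpha-1}\mathcal M.$$
As $\alpha<1$, the last term is absorbed in (6.3) when $A'$ is large. This proves stability.

Finally, $D_h$ is exact on $\Pi_k$, its stencils have diameter $O(h)$, and the absolute values of its weights sum to $O(h^{-2})$. Taylor's formula gives $\|D_h(u|_X)-f\|\le Ch^\sigma\|u\|_{C^{\sigma+2}(\overline\Omega)}$. Apply the stability estimate to $v=u|_X-u_h$. ∎

## 7. Concluding Remarks

On tori and closed manifolds, we have shown that the unmodified RBF-FD method is stable and convergent with stencils of bounded size. On Lipschitz domains, we have obtained stable square schemes of every order which agree with RBF-FD outside a strip of width $O(h)$.

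The results have two limitations. First, $K_0$ comes from a compactness argument, so we do not obtain its value. In particular, we do not justify the practical rule of taking about $2\dim\Pi_k$ nodes per stencil [4]. Second, Theorem 6.2 uses the boundary correction. We do not know whether uncorrected one-sided stencils are stable on all quasi-uniform nodes.

## 8. Appendix

### 8.1 Proof of Theorem 2.1

We use a Wiener lemma of the kind found in [2, 16, 22]. We include the argument because we need uniform constants.

**Lemma 8.1.** *Let $E$ be a kernel on $\mathbb R^d$ or on $Y\in\mathcal Y$, and let $\tau>0$ and $0<a<1$. Suppose that $|E|\le C$, $[E]_\tau\le C$ and $\|E\|_{L_2\to L_2}\le a$. Then $\sum_{j\ge1}[E^j]_\tau$ is bounded in terms of $C,a,\tau,d$.*

*Proof.* We have $\|E^j(x,\cdot)\|_{L_2}\le Ca^{j-1}$. Put $b_j:=\max\{1,a^{-j}[E^j]_\tau\}$. Splitting the integral at $|x-x'|=R\ge1$ gives
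$$a^{-j}[E^j]_0\lesssim R^{d/2}+R^{-\tau}b_j.$$
For $R=b_j^{1/(\tau+d/2)}$, the right side is $2b_j^\vartheta$, where $\vartheta=d/(2\tau+d)<1$. Since $[E^{2j}]_\tau\le2^{\tau+1}[E^j]_\tau[E^j]_0$, we obtain $b_{2j}\lesssim b_j^{1+\vartheta}$. Thus $\log b_{2^i}\lesssim(1+\vartheta)^i=o(2^i)$. Hence $[E^{2^i}]_\tau\le1/2$ for some $i$ depending only on the stated quantities. Submultiplicativity completes the proof. ∎

Since $\gamma/2>d/2$, restriction maps $H^{\gamma/2}(\mathbb R^d)$ boundedly into $\ell_2(Y)$. Disjoint bumps provide a bounded right inverse. By duality,
$$\Big\|\sum_\eta c_\eta\delta_\eta\Big\|_{H^{-\gamma/2}}\asymp\|c\|_{\ell_2}.\tag{8.1}$$
Let $\mathbf A:=(\Phi_P(\eta-\eta'))_{\eta,\eta'\in Y}$. This matrix is bounded on $\ell_2$. Since $\operatorname{Re}\widehat\Phi_P\gtrsim\langle\omega\rangle^{-\gamma}$, (8.1) gives $\operatorname{Re}(c^*\mathbf Ac)\gtrsim\|c\|_{\ell_2}^2$. So Lemma 8.1 applies to $I-\epsilon\mathbf A$ for a small $\epsilon>0$, and $[\mathbf A^{-1}]_\tau\lesssim1$.

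For $s$ and $\mu$ of growth $\tau$, equation (2.2) with $s|_Y=y$ is therefore equivalent to
$$\mu=\mathbf A^{-1}\big(y-(\Phi_P*s)|_Y\big),\qquad s=Es+\Phi_P*(\mathbf A^{-1}y),\tag{8.2}$$
where
$$Ef:=\Phi_P*f-\Phi_P*\big(\mathbf A^{-1}(\Phi_P*f)|_Y\big).$$
The kernel of $E$ is uniformly bounded, and $[E]_\tau\lesssim1$. It suffices to show that $\|E\|_{L_2\to L_2}\le a<1$ uniformly in $Y$. Lemma 8.1 then solves (8.2) uniquely by a Neumann series, with the required kernel bounds.

We first show that
$$\|g\|_{L_2}^2\lesssim\int|P|\,|\widehat g|^2\qquad\text{if }g\in H^{\gamma/2}\text{ and }g|_Y=0.\tag{8.3}$$
Write $g=g_0+g_1$, with frequencies in $|\omega|\le\epsilon$ and $|\omega|>\epsilon$ respectively. Compare $g_0$ with its value at a nearest point of $Y$ and use the Sobolev embedding. This gives
$$\|g_0\|_{L_2}\lesssim\|g_0|_Y\|_{\ell_2}+\|\nabla g_0\|_{H^d}\lesssim\|g_0|_Y\|_{\ell_2}+\epsilon\|g_0\|_{L_2}.$$
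For a small fixed $\epsilon$, we get $\|g_0\|_{L_2}\lesssim\|g_1|_Y\|_{\ell_2}\lesssim\|g_1\|_{H^{\gamma/2}}$. Since $|P|\gtrsim\langle\omega\rangle^\gamma$ for $|\omega|>\epsilon$, (8.3) follows.

Now let $f\in L_2$ and $g=Ef$. Then $g\in H^{\gamma/2}$, $g|_Y=0$, and $(1+P(D))g=f+\sum_\eta c_\eta\delta_\eta$ with $c\in\ell_2$. Pair this equation with $\bar g$ and take real parts. By (8.3), $(1+c')\|g\|_{L_2}^2\le\|f\|_{L_2}\|g\|_{L_2}$, with $c'>0$ independent of $Y$. ∎

### 8.2 Proof of Lemma 2.2

Part (i) follows by differentiating (2.2) and inserting the kernels of Theorem 2.1.

For (ii), note that $\widehat\Phi=1+O(|\omega|^{2m})$ and that $\Phi$ has finite absolute moments of all orders below $2m$. Hence $\Phi*q=q$ for polynomials $q$ of degree less than $2m$, and these are splines.

Next, the Fourier transform of $\phi-\Phi*\phi-\Phi$ vanishes away from the origin, so this function is a polynomial. Let $j:=\lfloor\beta\rfloor+1<2m$ and $\beta<\beta'<j$. Let $T_x$ be the Taylor polynomial of $\phi$ at $x$ of degree $j-1$. Treating $|z|\le|x|/2$ and $|z|>|x|/2$ separately, we find
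$$|(\phi-T_x)(x-z)|\lesssim|x|^{\beta'-j}|z|^j,\qquad|x|\ge2.$$
Integrating against $\Phi(z)$ shows that $\Phi*\phi-\phi\to0$ at infinity. Thus $\phi=\Phi*\phi+\Phi$, and $\phi(\cdot-\eta)$ is a spline. Uniqueness gives (ii).

For (iii), the splines $s_j=I_{Y_j}y_j$ and their coefficients $\mu_j$ have growth $\tau$ uniformly in $j$. By (2.2), the $s_j$ are locally equicontinuous. So every subsequence has a further subsequence along which $s_j$ converges locally uniformly and $\mu_j$ converges pointwise. Since $\tau<2m$, the tails in (2.2) and in its first two derivatives are uniformly small, and we may pass to the limit. By uniqueness, the limit is $I_Yy$. ∎

### 8.3 Proof of Lemma 4.1

We may assume that $U$ is real. Work in the chart $\kappa_x$, write $B_R:=B(0,R)$, and take $p=2d$. The interior $W^{2,p}$ estimate [13, Theorem 9.11] and the Sobolev embedding give
$$\|\nabla^2U\|_{L_p(B_{r/4})}\lesssim r^{d/p},\qquad|\nabla U|\lesssim r\ \text{ on }B_{r/4}.$$
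Let $L_x$ be the principal part of $L$ frozen at the origin. The coefficients of $L$ are Lipschitz, so
$$R^{-d/p}\|L_xU\|_{L_p(B_R)}\lesssim1+R(r/R)^{1/2}\lesssim1,\qquad R\le r/4.$$
By the Alexandrov maximum principle [13, Theorem 9.1], $U$ differs on $B_R$ by $O(R^2)$ from the solution $W$ of $L_xW=0$ with the same boundary values.

Let $e(R)$ be the distance from $U$ to $\Pi_2$ in $L_\infty(B_R)$. For $q\in\Pi_2$ we have $L_x^2(W-q)=0$. Interior estimates therefore give $|\nabla^3W|\lesssim R^{-3}(e(R)+R^2)$ on $B_{R/2}$. Hence
$$e(aR)\le Ca^3e(R)+CR^2,\qquad0<a\le1/2.$$
Fix $a$ with $Ca\le1/2$ and iterate, starting from $e(r/4)\le r^2$. We obtain $e(R)\lesssim R^2$ for all $R\le r/4$.

Let $q_R$ be a best approximation on $B_R$. The coefficients of order $j$ of $q_{2R}-q_R$ are $O(R^{2-j})$. Summing over dyadic scales shows that $q:=q_h$ has coefficients $O(\log(1/h))$, and that $|U-q|\lesssim R^2(1+\log(R/h))$ on $B_R$ for $h\le R\le r/4$. Since $t>2$, the lemma follows. ∎

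### 8.4 Proof of Lemma 6.1

We may assume that $U$ is real. Let $D:=\{\delta>(A-2)H\}$ and $b:=\max_{\mathbb R^d\setminus D}|U|$. On $D$, the distance to $\partial D$ is $\delta_D=\delta-(A-2)H\le2\ell$, and $\Theta\lesssim\ell^{\alpha-2}\lesssim\delta_D^{\alpha-2}$.

Every $y\in\partial D$ is the vertex of a cone outside $D$ whose aperture and radius $r_1$ depend only on $\Omega$. To obtain it, translate to $y$ an exterior cone of $\Omega$ at a nearest point of $\partial\Omega$. For small $\alpha>0$ there is a cone barrier $\psi_y$ (see [18]) with
$$\psi_y(x)\asymp|x-y|^\alpha,\qquad-\Delta\psi_y(x)\ge|x-y|^{\alpha-2},\qquad x\in D\cap B(y,r_1).$$
It is homogeneous of degree $\alpha$ about $y$. Its angular part $g$ solves $-\Delta_{\mathbb S^{d-1}}g-\alpha(\alpha+d-2)g=1$, with zero boundary values, outside a smaller spherical cap.

Choose $C'$ so that $C'-|x|^2\ge1$ on $\Omega$. Choose $C''\ge1$ so that $C''\psi_y>C'$ where $|x-y|\ge r_1/2$. On $D$ put
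$$W(x):=\min\Big\{C'-|x|^2,\ \inf_{y\in\partial D,\ |x-y|<r_1}C''\psi_y(x)\Big\}.$$
Then $0\le W\lesssim\delta_D^\alpha$. Consequently, near a point $x$, only the $\psi_y$ with $|x-y|\lesssim\delta_D(x)$ affect the minimum, and the first entry affects it only if $\delta_D(x)\gtrsim1$. So $W$ is locally an infimum of equi-Lipschitz supersolutions, and $-\Delta W\gtrsim\delta_D^{\alpha-2}$ in the sense of distributions. Since $V\ge0$, the maximum principle gives
$$|U|\le b+C\delta_D^\alpha\quad\text{on }D.\tag{8.4}$$

It remains to bound $b$. Take $x\notin D$ with $|U(x)|=b$. On $B(x,H)$ we have $V\ge H^{-2}$ and $\Theta\le2VH^\alpha$, and (8.4) gives $|U|\le b+CH^\alpha$. The function
$$\chi(z):=\frac{2d+|z-x|^2/H^2}{2d+1}$$
satisfies $(V-\Delta)\chi\ge0$ in this ball and equals $1$ on its boundary. Comparing $\pm U$ with $2H^\alpha+(b+CH^\alpha)\chi$ yields
$$b\le2H^\alpha+\frac{2d}{2d+1}(b+CH^\alpha).$$
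Thus $b\lesssim H^\alpha$, and (8.4) completes the proof. ∎

## References

1. P. M. Anselone, *Collectively Compact Operator Approximation Theory and Applications to Integral Equations*, Prentice-Hall, 1971.
2. B. A. Barnes, The spectrum of integral operators on Lebesgue spaces, *J. Operator Theory* 18 (1987).
3. V. Bayona, An insight into RBF-FD approximations augmented with polynomials, *Comput. Math. Appl.* 77 (2019).
4. V. Bayona, N. Flyer, B. Fornberg, G. A. Barnett, On the role of polynomials in RBF-FD approximations: II. Numerical solution of elliptic PDEs, *J. Comput. Phys.* 332 (2017).
5. A. Beurling, *Collected Works, Vol. 2: Harmonic Analysis*, Birkhäuser, 1989.
6. A. Bonito, R. DeVore, G. Petrova, J. W. Siegel, Convergence and error control of consistent PINNs for elliptic PDEs, arXiv:2406.09217.
7. M. D. Buhmann, Multivariate cardinal interpolation with radial-basis functions, *Constr. Approx.* 6 (1990).
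8. O. Davydov, Error bounds for a least squares meshless finite difference method on closed manifolds, *Adv. Comput. Math.* 49 (2023).
9. O. Davydov, R. Schaback, Error bounds for kernel-based numerical differentiation, *Numer. Math.* 132 (2016).
10. L. Demkowicz, A. Karafiat, T. Liszka, On some convergence results for FDM with irregular mesh, *Comput. Methods Appl. Mech. Engrg.* 42 (1984).
11. W. Erb, T. Hangelbroek, F. J. Narcowich, C. Rieger, J. D. Ward, Highly localized RBF Lagrange functions for finite difference methods on spheres, *BIT* 64 (2024).
12. B. Fornberg, N. Flyer, Solving PDEs with radial basis functions, *Acta Numer.* 24 (2015).
13. D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
14. T. Hangelbroek, F. J. Narcowich, J. D. Ward, Kernel approximation on manifolds I: Bounding the Lebesgue constant, *SIAM J. Math. Anal.* 42 (2010).
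15. T. Hangelbroek, C. Rieger, G. B. Wright, Spectral stability and perturbation results for kernel differentiation matrices on the sphere, preprint, 2023.
16. S. Jaffard, Propriétés des matrices « bien localisées » près de leur diagonale et quelques applications, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 7 (1990).
17. O. V. Matveev, Spline interpolation of functions of several variables and bases in Sobolev spaces, *Trudy Mat. Inst. Steklov.* 198 (1992).
18. K. Miller, Barriers on cones for uniformly elliptic operators, *Ann. Mat. Pura Appl.* 76 (1967).
19. R. Schaback, Error analysis of nodal meshless methods, in *Meshfree Methods for Partial Differential Equations VIII*, Springer, 2017.
20. B. Seibold, Minimal positive stencils in meshfree finite difference methods for the Poisson equation, *Comput. Methods Appl. Mech. Engrg.* 198 (2008).
21. L. Simon, Schauder estimates by scaling, *Calc. Var. Partial Differential Equations* 5 (1997).
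22. Q. Sun, Wiener's lemma for infinite matrices, *Trans. Amer. Math. Soc.* 359 (2007).
23. A. I. Tolstykh, D. A. Shirobokov, On using radial basis functions in a "finite difference mode" with applications to elasticity problems, *Comput. Mech.* 33 (2003).
24. I. Tominec, E. Larsson, A. Heryudono, A least squares radial basis function finite difference method with improved stability properties, *SIAM J. Sci. Comput.* 43 (2021).
25. H. Wendland, *Scattered Data Approximation*, Cambridge University Press, 2005.
26. G. B. Wright, A. Jones, V. Shankar, MGM: A meshfree geometric multilevel method for systems arising from elliptic equations on point cloud surfaces, *SIAM J. Sci. Comput.* 45 (2023).
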